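\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Triv}{Triv}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\add}{add}
\def\sgn{\mathrm{sgn}}
\def\tw{\mathrm{tw}}
\def\one{\mathbf 1}
\def\Z{\mathbb Z}\def\N{\mathbb N}\def\F{\mathbb F}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}
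\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\ot{\otimes}\def\bt{\boxtimes}

\title{Exotic Deligne categories in characteristic $p$,\\ and a classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the objects of all Frobenius exact symmetric tensor categories in characteristic $p$ up to local isomorphism, with no assumption on growth. This gives the complete list of Frobenius exact analogues of Deligne's category $\Rep(GL_t)$, together with their universal properties. The list is indexed by
\[
(\N\sqcup\Z_p)^{p-1}\times(\{0\}\sqcup\Z_p)^{(p-1)(p-2)}.
\]
The first factor is what interpolation of general linear groups in the Verlinde category predicts. The second comes from new tensor categories, which we construct. Their generating objects have a parity that is neither even nor odd, but is an arbitrary element of $\Z/2(p-1)$. In particular, every indecomposable $S_p$-module occurs in the $p$-th tensor power of some object of a Frobenius exact category.
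\end{abstract}

\tableofcontents

\section{Introduction}

A vector space is determined by its dimension. In characteristic zero, almost the same holds for an object of any symmetric tensor category: up to faithfully flat base change, it is either a super vector space or is determined by its dimension $t$. Equivalently, the universal tensor categories generated by one object are the categories $\Rep GL(m|n)$ and the abelian envelopes of Deligne's categories $\Rep(GL_t)$. This was conjectured by Deligne \cite{De2} and proved by Entova-Aizenbud, Hinich and Serganova \cite{EHS}.

Universal properties turn questions about functors into arithmetic. Kalinov and Mandelshtam \cite{KM} showed that functors between Deligne categories are governed by the semiring $R_+(t)$ spanned by the numbers $\binom tn$. They computed this semiring by $p$-adic conditions, and explained the answer through Deligne categories in characteristic $p$. That explanation was provisional, because the universal properties in characteristic $p$ were only conjectural. The categories in question were defined by Deligne as ultraproducts (see \cite{Ha}). Etingof, Harman and Ostrik \cite{EHO} introduced the $p$-adic dimension $\Dim X\in\Z_p$, given by
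\[
\sum_n \dim(\Sym^nX)z^n=(1-z)^{-\Dim X},
\]
and predicted that $\Rep(GL_t)$ classifies suitably ``good'' objects with $\Dim X=t$.

The underlying problem is to find \emph{all} the Deligne categories in characteristic $p$, that is, all the invariants of an object. Coulembier \cite{Co3} proved that universal categories exist abstractly, without listing them. In moderate growth, Frobenius exact categories fiber over the Verlinde category $\Ver_p$, by the theorem of Coulembier, Etingof and Ostrik \cite{CEO}. Finite categories fiber over higher Verlinde categories \cite{CF}. In this paper we solve the problem for Frobenius exact categories of arbitrary growth. This class contains all semisimple categories and Deligne's ultraproducts. We do not classify objects outside it.

Let $k$ be algebraically closed of characteristic $p$. A \emph{tensor category} is a symmetric rigid abelian $k$-linear category with $\Hom(\one,\one)=k$ and objects of finite length. Tensor functors are exact and symmetric. An object is \emph{bounded} if it generates a subcategory of moderate growth.

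The group $S_p$ has $(p-1)^2$ non-projective indecomposable modules $S$. For an object $X$, let $X_S$ be the multiplicity object of $S$ in $X^{\ot p}$. Modulo projectives, each $S$ is uniquely of the form $L\ot\chi$. Here $L$ is a simple object of $\Ver_p^+$, and $\chi$ lies in the group $\Pi$ generated by the Heller shift $\Omega$ of the trivial module. The group $\Pi$ has order $2(p-1)$ for odd $p$ and is trivial for $p=2$.

We call $X$ \emph{pure of parity} $\chi\in\Pi$ if $X_S=0$ for all $S\ne\chi$, and \emph{even} if moreover $\chi=1$. Odd vector spaces have parity $\sgn$. We call $S=L\ot\chi$ \emph{classical} if $\chi\in\{1,\sgn\}$, and \emph{exotic} otherwise. Only classical $S$ occur in $\Ver_p$. Our first main result is that all the other parities exist as well.

\begin{theorem}\label{A}
For every $\chi\in\Pi$ and $t\in\Z_p$ there is a Frobenius exact tensor category $\cU$ with an unbounded object $U$ of parity $\chi$ and $\Dim U=t$. Every unbounded object of parity $\chi$ and $p$-adic dimension $t$ in a Frobenius exact tensor category is the image of $U$ under a tensor functor.
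\end{theorem}

This is proved in Propositions \ref{heart} and \ref{frobexact}, Theorem \ref{functor} and Proposition \ref{pure}. The question of which $S_p$-modules can occur in $X^{\ot p}$ was raised in \cite[Question 7.3]{CEO}, and its version for all $S_n$ is the subject of \cite{Co2}. Theorem \ref{A} shows that they all occur (Corollary \ref{exotic}).

Our second main result says that there are no further invariants. We show that each $X_S$ is pure. If $X_S$ is bounded, then it is locally an even or an odd vector space, and we let $m_S(X)\in\N$ be the ordinary dimension of that space. Otherwise we put $m_S(X)=\Dim X_S\in\Z_p$. Thus $m_S(X)$ lies in the \emph{disjoint} union $\N\sqcup\Z_p$.

\begin{theorem}\label{B}
The map $X\mapsto m(X)=(m_S(X))_S$ is a bijection from the local isomorphism classes of objects of Frobenius exact tensor categories onto
\[
\prod_{S\ \mathrm{classical}}(\N\sqcup\Z_p)\ \times\prod_{S\ \mathrm{exotic}}(\{0\}\sqcup\Z_p).
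\]
For each $\tau$ in this set there is a Frobenius exact tensor category $\Rep(GL_\tau)$, generated by an object $X_\tau$, with the following property. For every Frobenius exact $\cC$, evaluation at $X_\tau$ is an equivalence from the groupoid of tensor functors $\Rep(GL_\tau)\to\cC$ to the groupoid of objects $X\in\cC$ with $m(X)=\tau$.
\end{theorem}

Section \ref{s-prelim} collects background. In Section \ref{s-poly} we twist strict polynomial functors by endo-permutation modules. In Section \ref{s-constr} we adjoin duals and obtain $\cU$ as the heart of a t-structure. In Section \ref{s-functors} we construct functors out of $\cU$, and in Section \ref{s-class} we prove Theorem \ref{B}. Section \ref{s-ex} contains examples, including a characteristic $p$ version of \cite[Theorem 1.2]{KM}.

\section{Preliminary information}\label{s-prelim}

\subsection{Local isomorphism}

If $\cO$ is a nonzero commutative ind-algebra in a tensor category, then $\cO\ot-$ is exact and faithful. A statement holds \emph{locally} if it holds after base change to some such $\cO$. For $X\in\cC$ and $X'\in\cC'$, write $X\sim X'$ if they are locally isomorphic in $\cC\bt\cC'$, that is, if the affine scheme $\Isom(X,X')$ is nonempty.

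Tensor functors $G,G'$ from $\cC,\cC'$ to a common target combine into an exact faithful functor on $\cC\bt\cC'$. So $X\sim X'$ if and only if $GX$ and $G'X'$ are locally isomorphic. Hence $\sim$ is an equivalence relation compatible with $\oplus$ and $\ot$, and $X\sim GX$. The next lemma is the torsor construction used in \cite{EHS}.

\begin{lemma}\label{torsor}
For $X\in\cC$, let $\Rep GL(X)$ be the tensor subcategory generated by $X$ in the category of representations in $\cC$ of the group scheme $GL(X)$. Evaluation at $X$ identifies tensor functors $\Rep GL(X)\to\cC'$ with the groupoid of objects $X'\in\cC'$ such that $X'\sim X$.
\end{lemma}

\begin{proof}
The condition $X'\sim X$ is necessary by the above. If it holds, then $\Isom(X,X')$ is a $GL(X)$-torsor in $\cC\bt\cC'$. Twisting by it is a tensor functor that sends $X$ to $X'$. It lands in $\cC'$, which is closed under subquotients in $\cC\bt\cC'$.

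For two functors $G_1,G_2$, we can check locally in $\cC\bt\cC'$ that $\Isom^\ot(G_1,G_2)\to\Isom(G_1X,G_2X)$ is an isomorphism. Any two tensor functors are locally isomorphic \cite[\S8]{De1}, so we may assume that both are the forgetful functor. Its automorphism group is $GL(X)$, since an automorphism is determined by its value on $X$.
\end{proof}

\subsection{Multiplicity objects}

We write $\add$ for the closure under finite sums and summands. Fix an exact faithful linear functor $\omega$ from $\cC$ to vector spaces. For a representation $V$ in $\cC$ of a finite group $G$, put $\langle V\rangle=\add\,\omega(V)$, following \cite{Co2}.

For an indecomposable $G$-module $M$, let $V_M\in\cC$ be the quotient of $\Hom_G(M,V)$ by the images of $\Hom_G(M',V)$ under all radical maps $M\to M'$. Then $M\in\langle V\rangle$ if and only if $V_M\neq0$. So $\langle V\rangle$ does not depend on $\omega$, and it is preserved by exact faithful functors and local isomorphisms. Applying this to $\cC\bt\cC\to\cC$ gives $\langle V\ot V'\rangle=\add(\omega V\ot\omega V')$. The multiplicity object of the trivial module is $\Triv_GV=\mathrm{im}(V^G\to V_G)$.

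\subsection{The Frobenius functor}

Let $\cV$ be the semisimplification of $\Rep S_p$. Its simple objects are the modules $S=L\ot\chi$, and its invertible objects form $\Pi$. We abbreviate $(X^{\ot p})_S$ to $X_S$. The enhanced Frobenius functor
\[
\Fr:\cC\to(\cC\bt\cV)^{\tw},\qquad \Fr(X)=\bigoplus_S X_S\bt S,
\]
is linear and symmetric monoidal \cite[\S3]{CEO}. Here $\tw$ denotes the Frobenius twist of the scalars. The twist does not affect parity, boundedness or $\Dim$, because the modules $S$ are defined over $\F_p$ and dimensions lie in $\F_p$ \cite[Lemma 2.2]{EHO}. The category $\cC$ is \emph{Frobenius exact} if $\Fr$ is exact. We use the following results.

\begin{enumerate}
\item[(F1)] For simple $L\in\Ver_p^+$ we have $\Fr(L)=\one\bt L$. The odd line has parity $\sgn$ \cite[Example 3.3]{CEO}.
\item[(F2)] The category $\cC$ is Frobenius exact if and only if $\Fr(u)\ne0$ for all nonzero $u:\one\to X$. This means that $u^{\ot p}$ does not factor through the image of $\sigma-1$, where $\sigma$ is a $p$-cycle. In this case all short exact sequences split locally. See \cite[Proposition 3.4]{CEO} and \cite[Theorem C and \S3]{Co1}.
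\item[(F3)] An object $X$ is bounded if and only if some skew-symmetrizer vanishes on it. It is unbounded if and only if every $kS_n$ acts faithfully on $X^{\ot n}$ \cite[\S4]{CEO}.
\item[(F4)] A Frobenius exact category of moderate growth has a tensor functor to $\Ver_p$ \cite[Theorem 1.1]{CEO}.
\end{enumerate}

By (F2), a category with a tensor functor to a Frobenius exact one is Frobenius exact. So is a Deligne product of Frobenius exact categories. Indeed, there we may assume $X=X'\bt X''$ and $u=\sum u_i'\bt u_i''$ with both families linearly independent, and $\Fr$ keeps them independent.

\begin{lemma}\label{normal}
If $\cC$ is Frobenius exact, then every representation $V$ of $G$ in $\cC$ is locally isomorphic to $\bigoplus_M M\ot V_M$.
\end{lemma}

\begin{proof}
Local splittings of $\Hom_G(M,V)\to V_M$ give a $G$-map $\bigoplus M\ot V_M\ot\cO\to V\ot\cO$ that is invertible on multiplicity objects. Under $\omega$, both sides become direct sums of copies of the finitely many indecomposables in $\langle V\rangle$. So the map is invertible.
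\end{proof}

\section{Twisted polynomial functors}\label{s-poly}

\subsection{The modules $E_n$}

Let $G\le S_n$. A $G$-set is \emph{Young} if it embeds in some $[m]^n$, where $[m]=\{1,\dots,m\}$. A $G$-module is \emph{Young} if it is a summand of some $(k^m)^{\ot n}$. Young modules are closed under sums, tensor products and duals. For modules of dimension prime to $p$, write $E\approx E'$ if $E\ot E'^*$ is Young. Then $\add(E\ot\mathrm{Young})=\add(E'\ot\mathrm{Young})$, since $k$ is a summand of $E'\ot E'^*$ and of $E\ot E^*$.

Call a finite simplicial $G$-complex $K$ a \emph{Moore complex} if:
\begin{itemize}
\item its vertex set is Young;
\item the stabilizer of each simplex fixes it pointwise;
\item for each $p$-subgroup $Q$, the reduced homology of $K^Q$ over $k$ is nonzero in exactly one degree $d(Q)\ge-1$.
\end{itemize}
Put $c_K(Q)=d(1)-d(Q)$, and let $H(K)$ be the reduced homology of $K$. Under joins, $c$ is additive and $H$ is multiplicative. This way of producing endo-permutation modules comes from Alperin \cite{Al} and Yal\c{c}\i n \cite{Ya}.

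\begin{lemma}\label{moore}
If $c_K=c_{K'}$, then $H(K)\ot H(K')^*$ is Young.
\end{lemma}

\begin{proof}
The reduced chain complex $C$ of $K$ consists of Young permutation modules. Its Brauer quotient at $Q$ is the reduced chain complex of $K^Q$. So all Brauer quotients of $C\ot C'^*$ have homology in one and the same degree.

A map of $p$-permutation modules that is injective (or surjective) on all Brauer quotients is split injective (or surjective) \cite[\S5.8]{Li}. Removing split pieces from both ends, we see that the homology of $C\ot C'^*$ is a summand of one of its terms.
\end{proof}

Let $K_n$ be the join of the discrete $S_n$-sets
\[
Z_m=[p]\times\{\text{surjections }[n]\to[m]\},\qquad 1\le m\le n,\quad m\equiv n\pmod{p-1}.
\]
If $Q$ has $o(Q)$ orbits on $[n]$, then $Z_m^Q$ is empty for $m>o(Q)$ and has at least two points otherwise. Since $o(Q)\equiv n\pmod{p-1}$, the complex $K_n$ is a Moore complex with
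\[
c_{K_n}(Q)=\frac{n-o(Q)}{p-1}.
\]
Put $E_n=H(K_n)=\bigotimes_m\ker(kZ_m\to k)$. Its dimension is $\pm1$ modulo $p$. The image of $E_p$ in $\cV$ is a nonzero multiple of $\Omega$.

\begin{lemma}\label{En}
We have $E_n\approx E_n$, and $E_{a+b}\approx E_a\bt E_b$ over $S_a\times S_b$. Over $S_a\wr S_p$ we have $E_{ap}\approx E_a^{\ot p}\ot T_a$, where $T_a$ is an $S_p$-module whose image in $\cV$ is a nonzero multiple of an element of $\Pi$.
\end{lemma}

\begin{proof}
The first two claims follow at once from Lemma \ref{moore}.

For the third, let $d=\lceil a/(p-1)\rceil$ be the number of join factors of $K_a$. Let $K$ be the barycentric subdivision of the $p$-fold join of $K_a$. Its vertices are $p$-tuples of (possibly empty) simplices of $K_a$, so they form a Young set. We have $H(K)=E_a^{\ot p}\ot\sgn^d$.

Suppose $Q\le S_a\wr S_p$ has $\bar o$ orbits on $[p]$. Then $K^Q$ is homeomorphic to the join of $\bar o$ spaces $K_a^{Q_i}$, where $Q_i\le S_a$ is induced by the stabilizer of a block and $\sum o(Q_i)=o(Q)$. Therefore
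\[
c_K(Q)=(p-\bar o)d+\frac{a\bar o-o(Q)}{p-1}=c_{K_{ap}}(Q)+e\,c_{K_p}(Q),\qquad e=(p-1)d-a\ge0.
\]
By Lemma \ref{moore} we may take $T_a=\sgn^d\ot(E_p^*)^{\ot e}$.
\end{proof}

\subsection{The category $\cP$}

From now on fix $j\geq 0$ and put
\[
\cM_n=\add(E_n^{\ot j}\ot\mathrm{Young})\subset\Rep S_n.
\]
This category contains $kS_n$ and has finitely many indecomposables. By Lemma \ref{En} and the projection formula, $\Res$ and $\Ind$ are biadjoint functors between $\cM_{a+b}$ and $\add(\cM_a\bt\cM_b)$.

Let $\cP_n$ be the category of linear functors from $\cM_n$ to finite-dimensional vector spaces, and let $\cP=\bigoplus\cP_n$. For $j=0$ these are the strict polynomial functors; compare \cite{Co2}. The projectives are $P_M=\Hom(M,-)$ and the injectives are $I_M=(M^*\ot-)_{S_n}$.

The rule $F\ot G=(F\bt G)\circ\Res$ is an exact symmetric tensor product, with $P_M\ot P_N=P_{\Ind(M\bt N)}$. It is biadjoint to the exact functor $rF=F\circ\Ind$, which preserves projectives and injectives. Mackey's formula gives
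\begin{equation}\label{mackey}
\Hom\Big(\bigotimes_l G_l,\bigotimes_i F_i\Big)=\bigoplus_{(n_{il})}\Hom_{\bt\cP_{n_{il}}}\big(\bt_l\, rG_l,\ \bt_i\, rF_i\big).
\end{equation}
The sum is over matrices with row sums $\deg F_i$ and column sums $\deg G_l$. We think of $n_{il}$ as the number of strands from $G_l$ to $F_i$.

Let $U=P_k\in\cP_1$. Then $U^{\ot n}$ is the forgetful functor on $\cM_n$, so $\langle U^{\ot n}\rangle=\cM_n$. In particular $U$ has parity $\Omega^j$.

\begin{lemma}\label{gldim}
The category $\cP_n$ has finite global dimension.
\end{lemma}

\begin{proof}
For $j=0$ it is the module category of a Schur algebra, where this is well known. In general put $E=E_n^{\ot j}$ and take $F\in\cP_n$. The functor $F(E\ot-)$ on Young modules has a finite projective resolution. Precomposition with $E^*\ot-$ is exact and sends $\Hom(M,-)$ to $P_{E\ot M}$. So $F(E\ot E^*\ot-)$ has finite projective dimension, and $F$ is a summand of it.
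\end{proof}

\begin{lemma}\label{frobP}
All objects of $\cP_a$ are pure of one parity $\chi_a$, and $F\mapsto F_{\chi_a}$ is an exact faithful functor $\cP_a\to\cP_{ap}$.
\end{lemma}

\begin{proof}
The $S_p$-module $F^{\ot p}(M')$ is an additive functor of the restriction of $M'$ to $S_a\wr S_p$. By Lemma \ref{En}, these restrictions have the same additive closure as the modules $M^{\ot p}\ot T$, where $M\in\cM_a$ and $T=T_a^{\ot j}$. On such a module the value is $F(M)^{\ot p}\ot T$. The multiplicity space of $S$ in it is the Frobenius twist of $F(M)$, tensored with the multiplicity space of $S$ in $T$. The latter is nonzero for exactly one $S$, which lies in $\Pi$.
\end{proof}

\subsection{Traces and dimensions}

Let $\cA\subset\cP$ be the monoidal subcategory of projectives. Any object $Y$ of a tensor category defines a symmetric monoidal functor on $\cA$ by $P_M(Y)=\Hom_{S_n}(M,Y^{\ot n})$.

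\begin{definition}
The object $Y$ is \emph{admissible} if $\langle Y^{\ot n}\rangle\subset\cM_n$ for all $n$. It has \emph{type $\cM$} if equality holds for all $n$.
\end{definition}

For admissible $Y$, the right exact extension $F\mapsto F(Y)$ to $\cP$ satisfies $\omega F(Y)=F(\omega Y^{\ot n})$. So it is exact and symmetric monoidal. It is faithful exactly when $Y$ has type $\cM$.

The next lemma extends the trace computation in \cite[\S2]{EHO}.

\begin{lemma}\label{trace}
Let $\varphi:F\ot H\to G\ot H$ be a morphism in $\cA$, and let $Y$ be any object. The partial trace of $\varphi(Y)$ over $H(Y)$ equals $\psi(Y)$ for some $\psi:F\to G$. One can choose $\psi$ to depend only on $\varphi$ and the numbers $\dim P_N(Y)$ with $\deg N\le\deg H$.
\end{lemma}

\begin{proof}
We induct on $\deg H$. By \eqref{mackey} we may assume that $\varphi$ is composed of maps
\[
F\to F_1\ot F_2,\quad H\to H_1\ot H_2,\quad F_1\ot H_1\to G,\quad F_2\ot H_2\to H
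\]
in $\cA$. If $\deg H_1>0$, we cut the loop along $H_2$ instead of $H$. The trace becomes the partial trace of
\[
F\ot H_2\to F_1\ot F_2\ot H_2\to F_1\ot H\to F_1\ot H_1\ot H_2\to G\ot H_2,
\]
and induction applies. Otherwise $\varphi=\varphi_1\ot\varphi_2$. Nilpotent endomorphisms have trace zero, so the trace of $\varphi_2(Y)$ is a fixed linear combination of the dimensions of the summands $P_N(Y)$ of $H(Y)$.
\end{proof}

Call $M\in\cM_n$ \emph{induced} if it is a summand of some $\Ind(M'\bt M'')$ with $M'\in\cM_a$, $M''\in\cM_b$ and $a,b>0$. If $n>0$ is not a power of $p$, then some $\binom na$ with $0<a<n$ is prime to $p$, so every $M$ is induced.

If $n=p^s$, then induced modules have dimension divisible by $p$. Choose an indecomposable $N_s\in\cM_n$ of dimension prime to $p$. Any $M\in\cM_n$ is a summand of $N_s\ot(N_s^*\ot M)$, and $N_s^*\ot M$ is Young. Hence $N_s$ is the only indecomposable in $\cM_n$ that is not induced. Put $e_s(Y)=\dim P_{N_s}(Y)\in\F_p$.

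\begin{lemma}\label{dims}
\begin{enumerate}
\item[(a)] For induced $M$ of degree at most $p^s$, the number $\dim P_M(Y)$ is a function of $e_0(Y),\dots,e_{s-1}(Y)$.
\item[(b)] Every sequence $(e_0,\dots,e_s)$ occurs for $Y=k^m$ with arbitrarily large $m$.
\item[(c)] There is a bijection $\F_p^{s+1}\to\Z/p^{s+1}$, compatible as $s$ varies, that sends $(e_0(Y),\dots,e_s(Y))$ to $\Dim Y$ for every admissible $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This dimension is the trace of an idempotent on $P_{M'}\ot P_{M''}$. Apply Lemma \ref{trace} twice and induct on the degree.

(b) We have $\dim P_{N_s}(k^m)=\sum_{l\le p^s}c_l\binom ml$ with $c_l\in\Z$ and $c_{p^s}=\dim N_s$. By Lucas' theorem, $e_s(k^m)$ is a nonzero multiple of the $s$-th digit of $m$ plus a function of the lower digits.

(c) Take a finite projective resolution of $\Sym^{p^s}U$. Evaluating it at $kS_{p^s}$ shows that the alternating multiplicity $c$ of $P_{N_s}$ satisfies $c\dim N_s\equiv1\pmod p$. So $\dim\Sym^{p^s}Y$ equals $c\,e_s$ plus a function of $e_0,\dots,e_{s-1}$. Up to sign, it is also the $s$-th digit of $-\Dim Y$.
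\end{proof}

\section{Construction of $\cU$}\label{s-constr}

Fix $t\in\Z_p$, and let $(e_s)$ correspond to it by Lemma \ref{dims}(c). Evaluation at $k^m$ is faithful on $\cA$ in degrees at most $m$. So Lemmas \ref{trace} and \ref{dims} give each $\varphi$ a unique partial trace $\psi$ in $\cA$, computed at $k^m$ for suitable large $m$. Each axiom of a traced monoidal category involves finitely many morphisms, so it is inherited from vector spaces.

Let $\cW$ be the additive closure of the rigid category that Joyal, Street and Verity \cite{JSV} attach to this trace. Its objects are sums of objects $F\ot G^*$ with $F,G\in\cA$, and
\[
\Hom_\cW(F\ot G^*,F'\ot G'^*)=\Hom_\cA(F\ot G',F'\ot G).
\]
Trace-preserving symmetric monoidal functors from $\cA$ to rigid categories extend uniquely to $\cW$. Put $\cD=K^b(\cW)$. By Lemmas \ref{trace} and \ref{dims}, each $Y\in\cC$ of type $\cM$ with $\Dim Y=t$ gives symmetric monoidal functors
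\[
\theta_Y:\cW\to\cC,\qquad \theta_Y:\cD\to D^b(\cC).
\]

\subsection{The t-structure}

We use a triangular decomposition of $\cW$, in the spirit of \cite{SS} and \cite{FG}. We say that $F\ot G^*$ has bidegree $(a,b)=(\deg F,\deg G)$ and \emph{level} $a+b$. Let $\cD_n\subset\cD$ be the triangulated subcategory generated by the objects of level at most $n$.

Let $\cL=\bigoplus\cL_{a,b}\subset\cW$ have the same objects as $\cW$, with morphisms spanned by the maps $f\ot g^*$. Lemma \ref{gldim} gives
\[
K^b(\cL_{a,b})=D^b(\cP_a\bt\cP_b^{\mathrm{op}}).
\]
For any $F\in\cP_a$ and $G\in\cP_b$ we thus have an object $F\bt G^*$ of the heart of this category. We write $F\ot G^*$ for its image in $\cD$.

An \emph{upward} morphism is a linear combination of composites
\[
F\ot G^*\to F\ot H\ot H^*\ot G^*\to F'\ot G'^*,
\]
given by a coevaluation (a \emph{cup}) and maps $F\ot H\to F'$ and $G'\to G\ot H$ in $\cA$. Upward morphisms are closed under composition. They form the summand of \eqref{mackey} with no strands from $F$ to $G$.

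If $rF=\bigoplus F_1\bt F_2$ and $rG=\bigoplus G_1\bt G_2$ with $\deg F_2=\deg G_2=i$, put
\[
\kappa_i(F\bt G^*)=\bigoplus\Hom(G_2,F_2)\ot F_1\bt G_1^*,\qquad \kappa=\bigoplus_{i\ge0}\kappa_i=\mathrm{id}\oplus\kappa_+.
\]
Upward morphisms $z\to x$ are then the same as $\cL$-morphisms $z\to\kappa x$. So $\kappa$ is a graded monad on $\cL$, and the upward morphisms form its category of free modules. The normalized bar resolution of the trivial module $x$ is therefore a bounded complex in $\cW$,
\[
\nabla x=(\cdots\to\kappa_+\kappa_+x\to\kappa_+x\to x),
\]
with $x$ in degree $0$. In $\cL$, the complex $\kappa\nabla x$ is naturally homotopy equivalent to $x$. Totalization extends $\nabla$ to a functor $K^b(\cL_{a,b})\to\cD$. Put $\Delta B=(\nabla B^*)^*$.

\begin{lemma}\label{homs}
Let $B_i=F_i\bt G_i^*$ with $F_i,G_i\in\cP$. Then
\[
\Hom^\bullet_\cD(\one,\nabla B_1\ot\cdots\ot\nabla B_s\ot B_{s+1}\ot\cdots\ot B_q)
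\]
is the summand of $\Ext_\cP^\bullet(\bigotimes G_i,\bigotimes F_i)$ given by $n_{ii}=0$ for $i\le s$. In particular, it vanishes in negative degrees.
\end{lemma}

\begin{proof}
For $x_i\in\cL$, let $T(x_1,\dots,x_q)$ be this summand of $\Hom_\cW(\one,\bigotimes x_i)$. It is a functor on $\cL^q$. By \eqref{mackey} and transitivity of $r$, composition with the universal upward maps $\kappa x_i\to x_i$ gives an isomorphism
\[
T(\kappa x_1,\dots,\kappa x_s,x_{s+1},\dots,x_q)\xrightarrow{\ \sim\ }\Hom_\cW\Big(\one,\bigotimes x_i\Big).
\]
Here $\kappa_nx_i$ accounts for the matrices with $n_{ii}=n$. The isomorphism is natural for upward maps in the first $s$ variables. Substitute $\nabla x_i$ for $x_i$ there and use $\kappa\nabla x_i\simeq x_i$. This proves the claim, naturally, for projective $F_i,G_i$. The general case follows by taking projective resolutions.
\end{proof}

\begin{prop}\label{heart}
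The category $\cD$ has a bounded t-structure whose heart $\cU=\cU_{j,t}$ is a tensor category. The functor $\cP\to\cU$ is exact, faithful and symmetric monoidal. So $U\in\cU$ is unbounded, has type $\cM$ and parity $\Omega^j$, and $\Dim U=t$.
\end{prop}

\begin{proof}
Let $B\in K^b(\cL_{a,b})$, and let $y\in\cW$ have level at most $n=a+b$. By Lemma \ref{homs}, $\Hom^\bullet(y,\nabla B)$ vanishes unless $y$ has bidegree $(a,b)$, and then it equals $\Hom^\bullet_\cL(y,B)$. The cone of $B\to\nabla B$ lies in $\cD_{n-1}$. Hence $\nabla$ identifies $\bigoplus_{a+b=n}K^b(\cL_{a,b})$ with the right orthogonal of $\cD_{n-1}$ in $\cD_n$, and the two generate $\cD_n$. The dual statement holds for $\Delta$.

This is a recollement, so we can glue the standard t-structures of the categories $D^b(\cP_a\bt\cP_b^{\mathrm{op}})$ \cite[\S1.4]{BBD}. We get a bounded t-structure whose heart has finite length. The part $\cD^{\ge0}$ is the extension closure of the objects $\nabla B[-i]$, and $\cD^{\le0}$ is that of the objects $\Delta B[i]$, where $B=F\bt G^*$ and $i\geq0$. Duality exchanges the two parts.

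An object $X$ lies in $\cD^{\ge0}$ if and only if $\Hom^\bullet(\Delta B,X)=\Hom^\bullet(\one,\nabla B^*\ot X)$ vanishes in negative degrees for all such $B$. By Lemma \ref{homs} this holds for $X=\nabla B_1\ot\nabla B_2$ and for $X=F\ot G^*$. So $\cD^{\ge0}$ is closed under $\ot$ and contains every $F\ot G^*$. By duality the same is true of $\cD^{\le0}$. Thus the heart is closed under tensor products and duals. It contains $\cP$, by the full embedding $D^b(\cP)=K^b(\cA)\subset\cD$.
\end{proof}

\subsection{A criterion for exactness}

Let $Y\in\cC$ have type $\cM$. Consider families of bilinear functors $\cM_a^*\times\cM_b\to\Ind\cC$, where $\cM_a^*$ consists of the duals of the modules in $\cM_a$. As in $\cP$, they form a symmetric monoidal abelian category with exact tensor product. Let $A$ and $B$ now denote its tautological objects of bidegrees $(1,0)$ and $(0,1)$. Define commutative algebras
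\[
\Lambda=\Sym(A\ot B),\qquad \Sigma(Y)=\Sym(Y\ot A\ \oplus\ Y^*\ot B).
\]
Their values at $(M^*,N)$ are
\[
(M^*\ot N)_{S_i}=\Hom_\cP(P_N,I_M)\qquad\text{and}\qquad I_M(Y)\ot P_N(Y)^*.
\]
The coevaluation of $Y$ gives an algebra map $\Lambda\to\Sigma(Y)$. On values it sends $f$ to $f(Y)$, so it is injective. We define $\Tor^\Lambda_\bullet(\Sigma(Y),\one)$ by the bar complex $\Lambda_+^{\ot\bullet}\ot\Sigma(Y)$.

\begin{lemma}\label{criterion}
Suppose that $\Dim Y=t$ and that $\Tor^\Lambda_{>0}(\Sigma(Y),\one)$ vanishes in total degrees at most $n$. Then $\theta_Y$ is t-exact on $\cD_n$.
\end{lemma}

\begin{proof}
The injectives of $\cP_a\bt\cP_b^{\mathrm{op}}$ are sums of objects $I=I_M\bt P_N^*$. By Lemma \ref{gldim} and duality, it is enough to show that $\theta_Y\nabla I$ lies in $D^{\ge0}(\cC)$ for $a+b\le n$.

For projective $G$, the functor $\kappa_i(F\bt G^*)$ extends to an exact functor of $F\in\cP$. Evaluation at $Y$ is also exact. So we can compute $\theta_Y\nabla I$ without resolving $I_M$, as the complex $(\kappa_+^\bullet I)(Y)$. If $\Res M=\bigoplus M_1\bt M_2$ and $\Res N=\bigoplus N_1\bt N_2$, then
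\[
(\kappa_iI)(Y)=\bigoplus\Hom(P_{N_2},I_{M_2})\ot I_{M_1}(Y)\ot P_{N_1}(Y)^*=(\Lambda_i\ot\Sigma(Y))(M^*,N).
\]
Inserting a cup is the action of $\Lambda$, and juxtaposing two cups is its multiplication. So this complex is the value of the bar complex at $(M^*,N)$.
\end{proof}

\begin{lemma}\label{copies}
If $Y$ has type $\cM$, then so does $Y\ot k^m$, and $\Tor^\Lambda_{>0}(\Sigma(Y\ot k^m),\one)$ vanishes in total degrees less than $m$.
\end{lemma}

\begin{proof}
The first claim is clear. We have $\Sigma(Y\ot k^m)=\Sigma(Y)^{\ot m}$, where the Hopf algebra $\Lambda$ acts by its coproduct. Filter each factor by $\Lambda\subset\Sigma(Y)$. Every layer with a tensor factor $\Lambda$ is a free module. The remaining layer $(\Sigma(Y)/\Lambda)^{\ot m}$ lies in degrees at least $m$.
\end{proof}

\subsection{Frobenius exactness}

\begin{prop}\label{frobexact}
The category $\cU$ is Frobenius exact.
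\end{prop}

\begin{proof}
Let $u:\one\to X$ be nonzero, with $X\in\cU\cap\cD_n$. Everything is graded by $a-b$, and we may work in degree $0$. Choose $m>pn$ prime to $p$, and let $U'$ be the generator of $\cU_{j,t/m}$. By Lemma \ref{frobP}, $\Fr$ is exact and faithful on $\cP$, so $\Fr(U')$ has type $\cM$. Put
\[
\theta=\theta_{U'\ot k^m},\qquad \theta'=\theta_{\Fr(U')\ot k^m}.
\]
Both functors are t-exact on $\cD_{pn}$ by Lemmas \ref{criterion} and \ref{copies}. We have $\theta'=\Fr\circ\,\theta$ on $\cA$, and hence on $\cW$. By Lemma \ref{frobP}, $\theta$ sends the degree $0$ part of $\cW$ to even objects.

Following \cite{EO}, consider the Tate cohomology $H(Z)=(\hat H^0\oplus\hat H^1)(C_p,Z^{\ot p})$. A short exact sequence $Z'\to Z\to Z''$ gives a periodic exact sequence
\[
H(Z')\to H(Z)\to H(Z'')\to H(Z'),
\]
because the mixed layers of $Z^{\ot p}$ are free over $C_p$. On even objects, $H(Z)=Z_1^{\oplus2}$ naturally.

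Represent $X'\in\cU\cap\cD_n$ by a complex $T$ over $\cW$. Both $\theta T$ and $H(\theta T)$ have cohomology only in degree $0$, the second because $\theta'T$ does. Replace the leftmost differential of $\theta T$ by its cokernel, and the rightmost by its kernel, until only degree $0$ remains. The periodic sequence shows that each step commutes with $H$. Hence the length of $H(\theta X')$ is twice that of $\theta'X'$.

This length is additive in $X'$, so all connecting maps vanish and $H\circ\theta$ is exact. Thus $\hat H^1(\theta u)\ne0$, and $(\theta u)^{\ot p}$ does not factor through the image of $\sigma-1$. Since $\theta$ is exact on $\cU\cap\cD_{pn}$, neither does $u^{\ot p}$. Now apply (F2).
\end{proof}

\section{Functors out of $\cU$}\label{s-functors}

We need the vanishing of Lemma \ref{copies} for $Y$ itself. An object of exotic parity has no local summand $\one$, so Deligne's method of splitting off lines is not available. We use a generic endomorphism instead.

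Let $Y\in\cC$ have type $\cM$, and put $\Lambda'=\Sym(A\ot B\ot k[x])$. An endomorphism $x$ of $Y\ot\cO$ gives an algebra map $\Lambda'\to\Sigma(Y)\ot\cO$, through the decorated cups $x^s:\one\to Y\ot Y^*\ot\cO$.

\begin{lemma}\label{generic}
There are $\cO\ne0$ and $x$ such that $\Lambda'\ot\cO\to\Sigma(Y)\ot\cO$ is injective after tensoring over $\cO$ with any module.
\end{lemma}

\begin{proof}
Let $x$ be the generic endomorphism over $\cO_0=\Sym(Y\ot Y^*)$. Let $V$ be a subspace of some $\Lambda'_i(M^*,N)$ with a basis $v_1,\dots,v_d$ homogeneous in $x$, and put $X_V=\Sigma(Y)(M^*,N)$. Each $v_l$ gives a map $\one\to X_V\ot\cO_0$. Let
\[
\delta_V:\one\to\cO_0\ot\Sym(X_V^{\oplus d})
\]
be the determinant of the matrix whose $(h,l)$ entry is $v_l$, placed in the $h$-th copy of $X_V$. Once $\delta_V$ is inverted, $V\to X_V$ becomes split injective. So we take
\[
\cO=\Big(\cO_0\ot\bigotimes_V\Sym(X_V^{\oplus d})\Big)[\delta_V^{-1}].
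\]
It remains to show that every finite product $\delta$ of the $\delta_V$, with repetitions allowed, is nonzero.

The vanishing of $\delta$ does not depend on $Y$. Indeed, $\delta$ is built from cups without any evaluation maps. It is the composite of a coevaluation $\one\to Y^{\ot n}\ot(Y^{\ot n})^*$ with the value at $Y$ of a morphism in $\cP\bt\cP^{\mathrm{op}}$. Embed the target of that morphism in some $F\bt G^*$. The morphism becomes $\sum\alpha_h\bt\beta_h^*$, and $\delta$ becomes the value at $Y$ of $\sum\alpha_h\beta_h:G\to F$. Evaluation at $Y$ is faithful, so $\delta=0$ if and only if $\sum\alpha_h\beta_h=0$ in $\cP$.

We may therefore take $Y=U\ot k^m$ in $\cU$, with $m$ large. Specialize $x$ to a diagonal matrix with distinct entries. The map then factors as
\[
\Lambda'\to\Lambda^{\ot m}\subset\Sigma(U)^{\ot m}=\Sigma(Y),
\]
and is injective on $\Sym(A\ot B\ot k[x]_{<m})$. So the finitely many maps $V\to X_V$ involved in $\delta$ are injective. They split locally by Proposition \ref{frobexact}. The splittings give a map to a nonzero algebra that sends $\delta$ to $1$.
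\end{proof}

\begin{lemma}\label{tor}
We have $\Tor^\Lambda_{>0}(\Sigma(Y),\one)=0$.
\end{lemma}

\begin{proof}
Take $\cO$ and $x$ from Lemma \ref{generic}. Put $\Sigma=\Sigma(Y)\ot\cO$, let $J$ be the ideal generated by $\Lambda_1'$, and put $\bar\Sigma=\Sigma/J$. We claim that the surjections
\[
\mu:\Lambda'_i\ot\bar\Sigma_{a,b}\to(J^i/J^{i+1})_{a+i,b+i}
\]
are isomorphisms.

Let $x$ act on each tensor factor $Y$, and by its transpose on each factor $Y^*$. Then polynomials that are symmetric in $a$ variables and in $b$ further variables act on $\Sigma_{a,b}$. They preserve $J$. They also preserve $\Lambda_i'\subset\Sigma_{i,i}$, where the two variables at the ends of a cup act alike. On $\Sigma_{i,i}\ot_\cO\Sigma_{a,b}$ consider the resultant
\[
\rho=\prod_{v,w}(v-w),
\]
where $v$ runs over the $2i$ variables of the first factor and $w$ over the $a+b$ variables of the second. Compose the coproduct of $\Sigma$, the operator $\rho$ and the projection to get
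\[
\nu:\Sigma_{a+i,b+i}\to\Sigma_{i,i}\ot_\cO\bar\Sigma_{a,b}.
\]

The coproduct of a decorated cup $q$ is $q\ot1+1\ot q$ plus cross terms, in which the cup joins the two factors. Any multiple of a cross term is killed by the factor $v-w$ of $\rho$ belonging to the ends of that cup. Multiples of $1\ot q$ vanish in $\bar\Sigma$. So only the terms $q\ot1$ contribute, and at most $i$ of them fit in bidegree $(i,i)$. Therefore $\nu$ kills $J^{i+1}$, and $\nu\mu$ is the composite
\[
\Lambda_i'\ot\bar\Sigma_{a,b}\xrightarrow{\ \rho\ }\Lambda_i'\ot\bar\Sigma_{a,b}\to\Sigma_{i,i}\ot_\cO\bar\Sigma_{a,b}.
\]
The second map is injective by Lemma \ref{generic}. For the first, filter $\Lambda_i'$ by degree in $x$. The leading term of $\rho$ is $\Sym^i$ of multiplication by $x^{2(a+b)}$, which is split injective. This proves the claim.

So $\mathrm{gr}_J\Sigma=\Lambda'\ot\bar\Sigma$, which is free over $\Lambda$. The $J$-adic filtration is finite in each bidegree, so the bar complex of $\Sigma$ has no higher homology. That complex is the bar complex of $\Sigma(Y)$ tensored with $\cO$, and the lemma follows.
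\end{proof}

Lemmas \ref{criterion} and \ref{tor} give the main result of this section. It does not require $\cC$ to be Frobenius exact.

\begin{theorem}\label{functor}
If $Y\in\cC$ has type $\cM$ and $\Dim Y=t$, then $\theta_Y$ restricts to a tensor functor $\cU_{j,t}\to\cC$ that sends $U$ to $Y$. \qed
\end{theorem}

\section{The classification}\label{s-class}

All tensor categories in this section are Frobenius exact.

\subsection{Pure objects}

\begin{lemma}\label{young}
If $Z$ is even, then $\langle Z^{\ot n}\rangle$ consists of Young modules.
\end{lemma}

\begin{proof}
We induct on $n$, for all even objects at once. Let $M\in\langle Z^{\ot n}\rangle$ be indecomposable, with $n>1$. If $M$ has an intransitive vertex, then it is a summand of $\Ind\Res M$ for a proper subgroup $S_a\times S_b$, and we are done.

Otherwise $n$ is a power of $p$. The group $H=S_p\wr S_{n/p}$ contains the normalizer of a Sylow subgroup of $S_n$, so $M|_H$ has a summand with a transitive vertex. By Lemma \ref{normal}, locally $Z^{\ot p}=Z_1\oplus Q$, where $Q$ is a summand of a representation induced from the trivial group. So $Z^{\ot n}|_H$ is locally the sum of:
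\begin{itemize}
\item $Z_1^{\ot n/p}$, inflated from $S_{n/p}$;
\item $Q^{\ot n/p}$, a summand of a representation induced from the complement $S_{n/p}\le H$;
\item mixed terms, induced from subgroups $S_p\wr(S_a\times S_b)$.
\end{itemize}
The subgroups in the last two cases are intransitive. The object $Z_1$ is even, since $Z_1\bt\one=\Fr(Z)$. By induction, the only summand with a transitive vertex in the first case is $k$. So $k$ is a summand of $M|_H$, and $M=k$ by the Green correspondence.
\end{proof}

\begin{prop}\label{pure}
Let $Y$ be pure of parity $\Omega^j$. If $Y$ is bounded, it is locally an even or an odd vector space. If $Y$ is unbounded, it has type $\cM$.
\end{prop}

\begin{proof}
The bounded case follows from (F4) and (F1). Let $Y$ be unbounded. The object $Y\bt U^*$ is even, so $\omega(Y^{\ot n})\ot(E_n^{\ot j})^*$ is Young by Lemma \ref{young}. Hence $Y$ is admissible. It remains to show that $F(Y)\ne0$ for every simple $F\in\cP$.

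Let $\Phi_s$ be the simple functor that is nonzero on $N_s$. The $\Phi_s$ are the only simple functors of positive degree that vanish on induced modules. Let $U^{(s)}\in\cP_{p^s}$ be obtained from $U$ by applying the functor of Lemma \ref{frobP} $s$ times. Since $\Fr$ is additive, $U^{(s)}(U\oplus U)=(U^{(s)})^{\oplus 2}$. On the other hand, for any $F$ of positive degree,
\[
F(U\oplus U)=F^{\oplus2}\oplus\bigoplus_{a,b>0}F\circ\Ind\circ\Res_{S_a\times S_b}.
\]
So $U^{(s)}$ vanishes on induced modules, and all its composition factors are $\Phi_s$.

The object $U^{(s)}(Y)$ is unbounded, because it differs from $\Fr^s(Y)$ by an invertible factor. Bounded objects are closed under extensions, by (F2) and (F3). Hence $\Phi_s(Y)$ is unbounded.

By adjunction and induction on the degree, a simple $F$ is both a quotient and a subobject of tensor products of the $\Phi_s$. So it is the image of a nonzero map between two such products. By \eqref{mackey}, both products are isomorphic to the same $\bigotimes\Phi_s^{\ot a_s}$, and the map is given by an element of $\bigotimes kS_{a_s}$. By (F3), this algebra acts faithfully on $\bigotimes\Phi_s(Y)^{\ot a_s}$. Thus $F(Y)\ne0$.
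\end{proof}

This completes the proof of Theorem \ref{A}.

\subsection{Reduction to pure objects}

Say that $X$ has \emph{invertible components} if $X_S=0$ for all $S\notin\Pi$.

\begin{lemma}\label{inv}
For every $X$ and $S$, the object $X_S$ has invertible components.
\end{lemma}

\begin{proof}
Since $\Fr$ is a tensor functor, $\Fr(X_S)\cong(\Fr X)_S$. The left side is $\bigoplus_T(X_S)_T\bt T$. The right side is a sum of objects of the form $(X_{S'})_{T'}\bt(S')_{T''}$. By (F1), each $(S')_{T''}\in\cV$ is zero or invertible.
\end{proof}

\begin{lemma}\label{purity}
If $X$ has invertible components, then each $X_\chi$ is pure.
\end{lemma}

\begin{proof}
We may assume that $p$ is odd. Let $N=C_p\rtimes\F_p^\times\le S_p$. Modulo projectives, the even powers of $\Omega$ restrict to the $p-1$ characters of $N$, and the odd powers restrict to Jordan blocks of size $p-1$ for $C_p$. By Lemma \ref{normal}, locally $X^{\ot p}|_N=V\oplus V'$. Here $V=\bigoplus_\alpha\alpha\ot X_\alpha$, summed over the characters $\alpha$, and $V'$ has only Jordan blocks of sizes $p-1$ and $p$.

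Index the factors of $X^{\ot p^2}=(X^{\ot p})^{\ot p}$ by $(v,w)\in\F_p^2$, where $w$ labels the block. Let $\Gamma=C\times C'$ be the group of translations in $v$ and in $w$. Then $GL_2(\F_p)$ acts on $T=\Triv_\Gamma(X^{\ot p^2})$.

Expand $(V\oplus V')^{\ot p}$. The mixed terms are induced from $C$, so they do not contribute to $T$. Neither does $V'^{\ot p}$: since $p$ is odd, its Jordan blocks over $C$ have sizes $p-1$ and $p$. So locally $T=\Triv_{C'}(V^{\ot p})$.

The shear $(v,w)\mapsto(v+w,w)$ lies in $C_p^{\,p}$ and acts trivially on $V^{\ot p}$. Its conjugates generate $SL_2(\F_p)$, so $GL_2(\F_p)$ acts on $T$ through the determinant. Now consider the summand
\[
\Triv_{C'}(X_1^{\ot p})=\bigoplus_\alpha(X_1)_\alpha.
\]
The element $\mathrm{diag}(a,1)$ acts trivially on it, while $\mathrm{diag}(1,a)$ acts on $(X_1)_\alpha$ by $\alpha(a)$. Hence $(X_1)_\alpha=0$ for every nontrivial even power $\alpha$ of $\Omega$.

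Suppose $(X_1)_\psi\ne0$. Then $\psi\in\Pi$ by Lemma \ref{inv}. Since $X_1\ot X_1$ is a summand of $(X\ot X)_1$, the previous paragraph applied to $X\ot X$ gives $\psi^2=1$. So $\psi\in\{1,\Omega^{p-1}\}$ is an even power, and $\psi=1$. Thus $X_1$ is even.

For general $\chi$, take $U$ of parity $\chi^{-1}$ from Theorem \ref{A}. Then $(X\bt U)_1=X_\chi\bt U_{\chi^{-1}}$ is even. The object $U_{\chi^{-1}}$ is nonzero and pure, because $\Fr(U)$ is. Hence $X_\chi$ is pure.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

Apply the tensor functor $\Fr$ twice to $X$. By Lemmas \ref{inv} and \ref{purity} we get
\[
X\sim\bigoplus_{S=L\ot\chi}L\bt Y(S),\qquad Y(S)\text{ pure of parity }\chi.
\]
Multiplicity objects commute with base change, so (F1) gives $X_S\sim Y(S)_\chi$. Conversely,
\[
Y(S)\sim\Fr Y(S)\sim(X_S\bt\chi)^{\tw}.
\]
Thus each $X_S$ is pure, and the class of $X$ determines, and is determined by, the classes of the $X_S$.

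The $Y(S)$ can be chosen independently. The operation $Z\mapsto(Z\bt\chi)^\tw$ is invertible on classes, preserves boundedness, and shifts parity by a fixed element. So $X_S$ ranges over all classes of pure objects of one fixed parity. By Theorem \ref{A}, the unbounded classes correspond bijectively to $\Z_p$ under $\Dim$. By Proposition \ref{pure} applied to $Y(S)$, the bounded classes are indexed by $\N$ if $\chi\in\{1,\sgn\}$, and reduce to $0$ otherwise. This proves the first assertion.

For the second, choose $X_\tau$ with $m(X_\tau)=\tau$ and put $\Rep(GL_\tau)=\Rep GL(X_\tau)$. Its forgetful functor shows that it is Frobenius exact, and Lemma \ref{torsor} gives the universal property. \qed

\section{Examples}\label{s-ex}

\subsection{Small primes}

For $p=2$, an object of a Frobenius exact category is either locally a vector space, or is determined locally by $\Dim X\in\Z_2$. For $p=3$ there are four parities $1,\Omega,\sgn,\Omega^{-1}$. Besides the groups $GL(m|n)$ and their $3$-adic versions in $m$ and $n$, there are two further $3$-adic parameters, which have no nonzero finite-dimensional counterparts.

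\subsection{Exotic categories}

\begin{corollary}\label{exotic}
Every indecomposable $S_p$-module occurs in $X^{\ot p}$ for some object $X$ of a Frobenius exact tensor category. If $\Omega^j\notin\{1,\sgn\}$, then $\cU_{j,t}$ has no exact symmetric monoidal linear functor to an ultraproduct of Frobenius exact categories of moderate growth.
\end{corollary}

\begin{proof}
The projective modules occur for $X=k^p$, and $L\ot\chi$ occurs for $X=L\bt U$ with $U$ of parity $\chi$. By (F4) and (F1), we have $X_S=0$ for exotic $S$ in every Frobenius exact category of moderate growth. The same then holds in any ultraproduct of them, whereas $U_{\Omega^j}\ne0$.
\end{proof}

Thus the exotic categories cannot be obtained by interpolating groups, supergroups, or group schemes in $\Ver_p$.

\subsection{Binomial coefficients}

For $t\in\Z_p$, write $\Rep_p(GL_t)$ for the category of Theorem \ref{B} that classifies unbounded even objects of $p$-adic dimension $t$.

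\begin{corollary}
Let $t,t'\in\Z_p$, with $t'$ algebraic over $\mathbb Q$ and not a nonnegative integer. A tensor functor $\Rep_p(GL_t)\to\Rep_p(GL_{t'})$ exists if and only if $t\in R_+(t')$.
\end{corollary}

\begin{proof}
There are tensor functors in both directions between $\Rep_p(GL_{t'})$ and $\cU=\cU_{0,t'}$. All objects of $\cU$ are even. So we must find the values of $\Dim$ on the unbounded objects of $\cU$. By \cite[Theorem 1.3]{KM}, $R_+(t')$ is a ring, so it consists of the values at $t'$ of all integer-valued polynomials.

By (F2), $\Dim$ is additive on exact sequences. The Grothendieck group of $\cU$ is spanned by the objects $F\ot G^*$. Let $f(m)=\dim F(k^m)$ and $g(m)=\dim G(k^m)$. By Lemma \ref{dims}, the bifunctor $\Sym^n(F\bt G^*)$ has the same dimension in $\F_p$ at $U$ as at $k^m$, for $m$ close to $t'$. Hence $\Dim(F\ot G^*)=f(t')g(t')\in R_+(t')$.

Conversely, if $t\in R_+(t')$, write $t-t'=\sum a_n\binom{t'}n$ with $a_n\ge0$. Then $U\oplus\bigoplus_n(\wedge^nU)^{\oplus a_n}$ is unbounded and has $p$-adic dimension $t$.
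\end{proof}

\end{document}
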